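# A short proof of the 8/3 bound for homeomorphs of 2-complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sankar proved that every $n$-vertex 3-graph with $C(t)n^{8/3}$ edges contains a homeomorph of the complete 3-graph $K_t^{(3)}$. We give a short, self-contained proof, with $C(t)=t^3$. It consists of an elementary graph-search lemma, one double count and a greedy embedding. In a separate section we use the same idea to improve the bound to $O_t(n^{5/2}\log n)$, which gives the optimal universal exponent.

## 1. Introduction

We regard a 3-uniform hypergraph (a *3-graph*) $H$ as a 2-dimensional simplicial complex, and write $|H|$ for its number of edges. For a 2-complex $X$, let $\mathrm{ex}_{\hom}(n,X)$ be the largest number of edges in an $n$-vertex 3-graph that contains no homeomorphic copy, or *homeomorph*, of $X$.

**Previous results.** Brown, Erdős and Sós [3] proved that $\mathrm{ex}_{\hom}(n,X)=\Theta(n^{5/2})$ when $X$ is the sphere. Kupavskii, Polyanskii, Tomon and Zakharov [7] extended this to closed orientable surfaces, and Sankar [8] to all closed surfaces. For general $X$, Keevash, Long, Narayanan and Scott [6] proved the bound $O(n^{14/5})$ and conjectured $O(n^{5/2})$. To my knowledge, the best previous general bound is Sankar's theorem [9, Theorem 1.1],
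$$\mathrm{ex}_{\hom}(n,K_t^{(3)})\le C(t)\,n^{8/3},$$
and the proof in [9] is the only one known. It gives $C(t)$ of order $t^5$.

**What is new.** The main purpose of this paper is a simpler proof of Sankar's theorem, in the following explicit form.

**Theorem 1.** *Let $t\ge3$. Every $n$-vertex 3-graph with at least $t^3n^{8/3}$ edges contains a subdivision, and hence a homeomorph, of $K_t^{(3)}$.*

The whole proof is in Sections 2 and 3, and it quotes no result beyond Hölder's inequality. Section 4, which is not needed for Theorem 1, takes the method further.

**Theorem 2.** *For every $t\ge3$ there is a constant $C$ such that every 3-graph with $n\ge2$ vertices and at least $Cn^{5/2}\log n$ edges contains a subdivision of $K_t^{(3)}$.*

Every finite 2-complex is a subcomplex of some $K_t^{(3)}$, so both bounds hold for every $X$. The sphere shows that the exponent $5/2$ cannot be lowered. This determines the universal exponent in dimension two, which is asked for in [9, Section 6.3]. I do not remove the logarithm, so the conjecture of [6] is proved only up to that factor.

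**Why the proof is simpler.** The proof in [9] works with pairs of vertices that are likely to be joined through a random vertex set. This relation is not transitive, so the 4-cycles to be filled with discs must be controlled individually. That takes a degree-weighted count of inadmissible paths, the selection of a link graph, a weighted dependent random choice argument and a random embedding.

Lemma 3 below replaces this relation by an *equivalence relation*, at the cost of only $O(n)$ edges. It is then enough to check one common pair $e$ against the triples of branch vertices. No weights are needed, and all the required discs exist by transitivity.

**Credit.** The shape of the subdivision follows [6, 9]. Building discs from paths in a common link goes back to [3, 7]. Keeping discs disjoint by a random colouring comes from [7], and I use spare colours as in [9, Lemma 3.1]. The double count is the standard one behind dependent random choice [1, 4]. The proof of Lemma 3 is in the spirit of the edge-sampling lemma of Karger, Klein and Tarjan [5]. Section 4 also uses Awerbuch's ball-growing technique [2].

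## 2. A partition lemma

A partition *cuts* a pair of vertices if they lie in different parts.

**Lemma 3.** *Colour the vertices of an $n$-vertex graph independently and uniformly with $m$ colours. There is a partition of the vertices, depending on the colouring, such that:*

*(a) for every colour, any two vertices in the same part are joined by a path whose internal vertices all have that colour;*

*(b) the expected number of cut edges is at most $m(m-1)n$.*

**Proof.** Fix one colour, say red. We build parts one at a time, breaking ties by a fixed order of the vertices. Start a new part with one unassigned vertex. While the part contains an uninspected vertex, *inspect* the colour of one such vertex. If it is red, add all its unassigned neighbours to the part. When the whole part has been inspected, start the next one.

Each part is spanned by a rooted tree in which only red vertices have children. So (a) holds for red.

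Fix a vertex $y$. Every neighbour of $y$ in an earlier part was inspected while $y$ was unassigned, so it is not red. Thus, if $y$ has at least $j$ neighbours in earlier parts, the first $j$ neighbours of $y$ to be inspected were all non-red. Each inspection finds red with probability $1/m$, whatever happened before. So the expected number of neighbours of $y$ in earlier parts is at most
$$\sum_{j\ge1}(1-1/m)^j=m-1.$$
Summing over $y$, the expected number of cut edges is at most $(m-1)n$.

Do this for each of the $m$ colours and take the common refinement. ∎

## 3. Proof of Theorem 1

Let $H$ have vertex set $V$. For a pair $e\subseteq V$, let $N(e)$ be the set of vertices $a$ with $e\cup\{a\}\in H$. For nonempty $S\subseteq V$, the *common link* $L_S$ is the graph on $V$ whose edges are the pairs $e$ with $S\subseteq N(e)$. Put $m=t^3$, so that
$$t+\binom t2+\binom t3+3\binom t3\le m. \tag{1}$$

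**Colouring.** Colour $V$ at random with $m$ colours. Using this one colouring, let $\pi_P$ be the partition that Lemma 3 gives for $L_P$, for each pair $P$. For a triple $T$, let $\pi_T$ be the common refinement of the three partitions $\pi_P$ with $P\subset T$.

Call a triple $T\subseteq N(e)$ *good for $e$* if $e$ lies inside a part of $\pi_T$ with at least $m$ vertices. Otherwise call it *bad for $e$*.

If $T$ is bad for $e$, then either $e$ is a cut edge of one of the three graphs $L_P$ with $P\subset T$, or $e$ is one of the at most $mn$ pairs inside parts of $\pi_T$ of size less than $m$. So in expectation each $T$ is bad for at most $3m(m-1)n+mn\le3m^2n$ pairs $e$. Fix a colouring for which the total number of bad $(T,e)$ is at most
$$3m^2n\binom n3\le \frac{m^2n^4}{2}.$$

**Counting.** We claim that there are a pair $e$ and a $t$-set $A\subseteq N(e)$ all of whose triples are good for $e$. Suppose not. Then every pair $e$ satisfies
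$$\big(|N(e)|/t\big)^3\le 1+\#\{T: T\text{ is bad for }e\}. \tag{2}$$
This is trivial if $|N(e)|<t$. Otherwise, a random $t$-subset of $N(e)$ always contains a bad triple, and it contains any given triple with probability at most $(t/|N(e)|)^3$.

Summing (2) over $e$ gives $\sum_e|N(e)|^3\le t^3m^2n^4=t^9n^4$. By Hölder's inequality,
$$3|H|=\sum_e|N(e)|\le (n^2)^{2/3}(t^9n^4)^{1/3}=t^3n^{8/3},$$
a contradiction. Fix $e$ and $A$ as in the claim.

**Embedding.** For each pair or triple $S\subseteq A$, let $U_S$ be the part of $\pi_S$ containing $e$. Then $U_T\subseteq U_P$ whenever $P\subset T$, and all these parts have at least $m$ vertices. By (1), we can greedily choose distinct vertices $x_S\in U_S\setminus A$.

Again by (1), at least $3\binom t3$ colours appear neither on $A$ nor on any $x_S$. Assign a different one of these colours to each inclusion $P\subset T$ of a pair in a triple of $A$. Since $x_P,x_T\in U_P$, Lemma 3(a) gives a path $Q_{P,T}$ in $L_P$ from $x_P$ to $x_T$ whose internal vertices have the assigned colour. The interiors of these paths are disjoint from each other, from $A$ and from all the $x_S$. By the definition of $L_P$, the 3-graph $H$ contains all the triples
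$$\{a\}\cup f,\qquad\text{where } a\in P\subset T\subseteq A\text{ and } f\text{ is an edge of }Q_{P,T}. \tag{3}$$

These triples form a subdivision of the complete 3-graph on $A$. Indeed, its barycentric subdivision has the triangles $\{a,x_P,x_T\}$ with $a\in P\subset T$. Subdividing each edge $x_Px_T$ into the path $Q_{P,T}$, together with the two triangles containing that edge, gives exactly (3). ∎

## 4. The exponent 5/2

To prove Theorem 2 we use the partition idea twice: once to fill 4-cycles with triangles, and once to fill 6-cycles with 4-cycles. The second use needs short paths.

**Lemma 4.** *Let $n\ge2$. Let $F$ be a graph on $s\le n$ vertices, with edge weights in $[0,1]$ of total $w(F)$. Colour its vertices independently and uniformly with $m$ colours. There is a partition satisfying Lemma 3(a) with paths of length at most $\lceil6m^2\log_2n\rceil$, for which the expected weight of the cut edges is at most $m^2s+w(F)/m$.*

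**Proof.** Put $\delta=1/m^2$. Fix the colour red and run the search of Lemma 3 in rounds, with a stopping rule.

Just before a part is started, let $F'$ be the graph induced on the unassigned vertices. Let $W(S)$ be $1$ plus the weight of the edges of $F'$ that meet $S$. Let $S_0$ consist of the starting vertex. Given $S_i$, inspect its uninspected vertices, add the unassigned neighbours of the red ones, and call the result $S_{i+1}$. Stop at the first $i$ with
$$W(S_{i+1})\le(1+\delta)W(S_i).$$
The part is $S_{i+1}$, and the vertices of $S_{i+1}\setminus S_i$ are never inspected.

Since $2^{\delta i}\le(1+\delta)^i\le W(S_i)\le n^2$, paths in the spanning tree of the part have length at most $2i+2\le6m^2\log_2n$.

Classify each cut edge by its end in the earlier part. Exactly as in Lemma 3, the expected number of cut edges for which this end was inspected is at most $(m-1)s$. The cut edges for which this end lies in $S_{i+1}\setminus S_i$ have weight at most $W(S_{i+1})-W(S_i)\le\delta W(S_i)$. There are at most $s$ parts, and each edge contributes to $W(S_i)$ for at most one part. So these weights total at most $\delta(s+w(F))$.

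The expected cut weight is therefore at most $ms+\delta w(F)$. Now take the common refinement over the $m$ colours. ∎

**Proof of Theorem 2.** Set
$$m=2t^3,\qquad \ell=\lceil6m^2\log_2n\rceil,\qquad M=m\ell,\qquad d=2mM\sqrt n.$$
We show that $5dn^2=O(t^{12}n^{5/2}\log n)$ edges suffice. A random partition of $V$ into three classes keeps each edge with probability $2/9$. So we may assume that $H$ is 3-partite and $|H|\ge dn^2$.

**Step 1: a link in which 4-cycles can be filled.** Apply Lemma 3 with $M$ colours to all the graphs $L_P$. Fix a colouring for which the partitions $\pi_P$ cut at most $M^2n^3/2$ edges of these graphs in total.

If $axy$ is a path in the link $L_u=L_{\{u\}}$, then $ux$ is an edge of $L_{\{a,y\}}$. Call the path *sound* if $\pi_{\{a,y\}}$ does not cut $ux$. Let $\beta_u$ be the number of unsound paths in $L_u$, counting both directions. Then
$$\sum_u\beta_u\le2M^2n^3\qquad\text{and}\qquad\sum_u|E(L_u)|\ge3dn^2.$$
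Hence we can fix $u$ with $|E(L_u)|\ge2dn+d\beta_u/(2M^2n)$.

Repeatedly delete vertices of degree less than $d$ from $L_u$. This loses at most $dn$ edges. It leaves a bipartite graph $G$, of minimum degree at least $d$, whose number of edges $q$ satisfies
$$q\ge dn\qquad\text{and}\qquad \beta_u\le 2M^2nq/d. \tag{4}$$
Below, degrees, neighbourhoods $\Gamma(\cdot)$ and sound paths are taken in $G$.

A *square* is a 4-cycle formed by two sound paths $axy$ and $ax'y$. In a square, $x$ and $x'$ both lie in the part of $\pi_{\{a,y\}}$ containing $u$. So they are joined by a path in $L_{\{a,y\}}$ whose interior has any prescribed colour. This path has length at least two, since $x$ and $x'$ lie in the same vertex class of $H$. Joining it to $a$ and to $y$ gives a disc in $H$ bounded by the square. Every simplex of this disc that is not on its boundary contains an interior vertex.

It therefore suffices to prove the following.

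> **(∗)** $G$ contains the 1-skeleton of a subdivision of $K_t^{(3)}$ whose 2-cells are bounded by squares, and which has at most $M$ vertices and 2-cells altogether.

Indeed, we can then fill each square using its own colour, chosen among the colours absent from that skeleton.

**Step 2: most walks of length three are good.** For $a,z$ on opposite sides of $G$, let $F_{az}$ be the bipartite graph on $\Gamma(a)\cup\Gamma(z)$ in which $xy$ is an edge when $axy$ and $xyz$ are both sound paths. Give this edge the weight
$$w(xy)=\frac{d^2}{\deg x\,\deg y}\le1.$$
Give each vertex a second random colour, its *shade*, from $m$ possibilities. Let $\sigma_{az}$ be the partition of $F_{az}$ that Lemma 4 gives for the shades.

Call a walk $abyz$ in $G$ *good* if:

- $by$ is an edge of $F_{az}$ that is not cut by $\sigma_{az}$; and
- there are at least $m$ sound paths from $a$ to $y$.

Take a random walk $abyz$ in which $ab$ is a uniformly random directed edge. Then $by$ is also a uniformly random directed edge. So each of $aby$ and $byz$ takes any given value with probability at most $1/(2qd)$. The walk can fail to be good in four ways.

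1. We have $a=y$ or $b=z$. This has probability at most $2/d$.
2. One of $aby$ and $byz$ is an unsound path. By (4), this has probability at most $2M^2n/d^2$.
3. The path $aby$ is sound, but there are fewer than $m$ sound paths from $a$ to $y$. This has probability at most $mn^2/(2qd)\le mn/d^2$.
4. The pair $by$ is an edge of $F_{az}$ cut by $\sigma_{az}$.

For the last case, note that the walk corresponding to an edge $by$ of $F_{az}$ has probability $w(by)/(2qd^2)$. In particular, $\sum_{a,z}w(F_{az})\le2qd^2$. By Lemma 4, the probability of case 4, averaged over the shades, is at most
$$\frac1{2qd^2}\sum_{a,z}\Big(m^2(\deg a+\deg z)+\frac{w(F_{az})}m\Big)\le\frac{2m^2n}{d^2}+\frac1m.$$
Fix shades for which this bound holds. Apart from $1/m$, each of the four terms obtained is at most $1/m^2$. So the walk is good with probability at least $1-2/m$.

**Step 3: a subdivision into hexagons.** Choose $b$ with probability proportional to its degree. Choose independent uniform neighbours $y$ and $a_T$ of $b$, with one $a_T$ for each triple $T\subseteq\{1,\dots,t\}$. Then choose a uniform neighbour $z$ of $y$.

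Each walk $a_Tbyz$ is distributed as in Step 2, and there are $r=\binom t3\le m/12$ of them. So with probability at least $1-2r/m-r^2/d\ge1/2$, all these walks are good and the $a_T$ are distinct. Fix $b$ and distinct vertices $a_T$ for which the conditional probability is at least $1/2$.

Put $Y=\Gamma(b)$. Let $J$ be the graph of those edges $yz$, with $y\in Y$, for which every walk $a_Tbyz$ is good. Each choice of $(y,z)$ has probability at most $1/(|Y|d)$, so $|E(J)|\ge|Y|d/2$.

Call a pair in $Y$ *light* if it has fewer than $t^2$ common neighbours in $J$. Suppose that every $t$-subset of $Y$ contains a light pair. Apply the argument for (2), with pairs in place of triples, to the $J$-neighbourhood of each $z\notin Y$. Since $|Y|\ge d\ge\sqrt n$, this gives
$$\sum_{z\notin Y}\big(\deg_J(z)/t\big)^2\le n+t^2\binom{|Y|}2\le t^2|Y|^2.$$
By Cauchy–Schwarz, $|E(J)|\le t^2|Y|\sqrt n<|Y|d/2$, a contradiction.

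So there are distinct $y_1,\dots,y_t\in Y$ with no light pair. Greedily choose distinct common $J$-neighbours $z_{ij}$ of the pairs $y_i,y_j$. All the walks $a_Tby_iz_{ij}$ are good, so $a_T\ne y_i$, and there are at least $m$ sound paths from $a_T$ to $y_i$. For each $T$ and each $i\in T$, choose such a path $a_Tx_{Ti}y_i$, with $x_{Ti}$ distinct from the $z_{ij}$ and from the middle vertices already chosen.

The paths $y_iz_{ij}y_j$ and $a_Tx_{Ti}y_i$ form a graph that we call the *frame*. It is the 1-skeleton of a subdivision of $K_t^{(3)}$ in which each triangle $T$ is split into three hexagons
$$a_T\,x_{Ti}\,y_i\,z_{ij}\,y_j\,x_{Tj}\qquad(\{i,j\}\subset T).$$

**Step 4: tiling the hexagons with squares.** The frame has $t+\binom t2+4\binom t3\le m/2$ vertices and $3\binom t3\le m/4$ hexagons. So we can give each hexagon its own shade that does not appear on the frame.

Consider the hexagon displayed above, and write $a=a_T$ and $z=z_{ij}$. Both $y_i$ and $y_j$ lie in the part of $\sigma_{az}$ containing $b$. Hence $F_{az}$ contains a path
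$$y_i=v_1,\ v_2,\ \dots,\ v_{2k-1}=y_j$$
of length $2k-2\le\ell$ whose interior has the shade of this hexagon. Put $v_0=x_{Ti}$ and $v_{2k}=x_{Tj}$.

Draw $v_0,\dots,v_{2k}$ along a line. Put $a$ above the line, joined to the vertices of even index, and put $z$ below it, joined to those of odd index. This tiles the hexagon with the 4-cycles
$$a\,v_{h-1}v_hv_{h+1}\ \ (h\text{ odd}),\qquad z\,v_{h-1}v_hv_{h+1}\ \ (h\text{ even}),\qquad 1\le h\le 2k-1.$$

All of these are squares. For odd $h$, the paths $av_{h\pm1}v_h$ are sound, by the definition of $F_{az}$ or by the choice of $v_0$ and $v_{2k}$. For even $h$, the paths $v_hv_{h\pm1}z$ are sound by the definition of $F_{az}$.

Every edge inside the hexagon contains one of the new vertices $v_2,\dots,v_{2k-2}$. By the choice of shades, these vertices lie neither in the frame nor in any other hexagon. So the tilings together form a subdivision of $K_t^{(3)}$ into squares.

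Each hexagon contributes $2k-3$ new vertices and $2k-1$ squares, which is at most $2\ell$ in all. The total number of vertices and squares is thus at most $m/2+(m/4)\cdot2\ell\le M$. This proves (∗), and with it Theorem 2. ∎

## References

[1] N. Alon, M. Krivelevich and B. Sudakov, Turán numbers of bipartite graphs and related Ramsey-type questions, *Combin. Probab. Comput.* 12 (2003), 477–494.

[2] B. Awerbuch, Complexity of network synchronization, *J. ACM* 32 (1985), 804–823.

[3] W. G. Brown, P. Erdős and V. T. Sós, On the existence of triangulated spheres in 3-graphs, and related problems, *Period. Math. Hungar.* 3 (1973), 221–228.

[4] Z. Füredi, On a Turán type problem of Erdős, *Combinatorica* 11 (1991), 75–79.

[5] D. R. Karger, P. N. Klein and R. E. Tarjan, A randomized linear-time algorithm to find minimum spanning trees, *J. ACM* 42 (1995), 321–328.

[6] P. Keevash, J. Long, B. Narayanan and A. Scott, A universal exponent for homeomorphs, *Israel J. Math.* 243 (2021), 141–154.

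[7] A. Kupavskii, A. Polyanskii, I. Tomon and D. Zakharov, The extremal number of surfaces, arXiv:2010.07191.

[8] M. Sankar, The Turán number of surfaces, arXiv:2210.11041.

[9] M. Sankar, An improved Turán exponent for 2-complexes, arXiv:2408.09029.
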